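\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\title[Blow-up for the inelastic Boltzmann equation]{On Measure Solutions of the
Inelastic Boltzmann Equation: Finite Time Blow-up and Concentration of Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}
\newcommand{\vep}{\varepsilon}
\newcommand{\gm}{\gamma}
\newcommand{\sg}{\sigma}
\newcommand{\og}{\omega}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\vr}{v_{\parallel}}
\newcommand{\vt}{v_{\perp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
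\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The Boltzmann equation for inelastic hard spheres in three space dimensions is
shown to develop singularities in finite time from Schwartz initial data, for
every restitution coefficient $e<1$. Blow-up occurs for each spherically
symmetric datum whose radial momentum in some ball points inward, as soon as the
Knudsen number is small enough. More generally, for hard potentials with or
without cutoff and for constant or viscoelastic restitution, every symmetric
\emph{measure weak solution} with such a datum carries a fixed amount of mass
through arbitrarily small spheres about the origin. For hard spheres we also
continue the solution by a regularization and show that a Dirac mass appears. The
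proofs rest on a space-time \emph{moment production estimate} in which the
collision operator is controlled by the dissipation of energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

This paper is concerned with the spatially inhomogeneous Boltzmann equation for a
gas with inelastic collisions. In the homogeneous elastic case, Lu and Mouhot
\cite{LM} showed that any measure with finite mass and energy generates a global
solution, which acquires moments of all orders at once. We ask what survives when
the particles move in space and lose energy in collisions. Our main results are
that a form of moment production survives, and that it rules out global
regularity: smooth solutions of finite mass and energy blow up in finite time.

\subsection{The inelastic Boltzmann equation}

\subsubsection{The equation}
The density $f=f_t(x,v)\ge0$ of the particles obeys
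\begin{equation}\label{B}
\cT f:=\p_tf+v\cdot\nabla_xf=\frac1\kappa\,Q(f,f),\qquad (x,v)\in\R^3\times\R^3,
\end{equation}
where $\kappa>0$ is the Knudsen number and $Q$ acts on the variable $v$. A
collision with parameter $\sg\in\Sp$ changes the velocities $v,v_*$ into
\begin{equation}\label{coll}
v'=v-\beta z,\qquad v_*'=v_*+\beta z,\qquad
z=\frac{u-|u|\sg}{2},\qquad u=v-v_*,\qquad \beta=\frac{1+e}{2}.
\end{equation}
The restitution coefficient $e=e(|z|)\in[0,1]$ is a Borel function of the impact
speed $|z|$. If $\theta$ is the angle between $u$ and $\sg$, then
$z\cdot u=|z|^2=|u|^2\sin^2(\theta/2)$. Hence momentum is conserved and
\begin{equation}\label{loss}
|v'|^2+|v_*'|^2-|v|^2-|v_*|^2=-\tfrac12(1-e^2)|z|^2 .
\end{equation}

\subsubsection{The collision kernel}
Collisions take place at the rate $B(u,\sg)=|u|^\gm b(\cos\theta)$, where $b\ge0$
is a Borel function. We use two sets of assumptions.
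\begin{itemize}
\item[{\bf (H0)}] $0\le\gm\le2$, \
$0<A:=\int_{\Sp}b(\cos\theta)\sin^2(\theta/2)\dd\sg<\infty$, \ and
\[
1-e(s)^2\ge\eta\min\{s,1\}^{\alpha}\quad\forall\,s>0,\qquad\text{for some }
\eta>0,\quad 0\le\alpha\le\min\{1,2-\gm\}.
\]
\item[{\bf (H1)}] $\gm=1$, \ $b\equiv1/(4\pi)$, \ and $e\in[0,1)$ is constant.
\end{itemize}
Assumption {\bf (H1)} is the standard model of inelastic hard spheres, and it
implies {\bf (H0)}. Assumption {\bf (H0)} requires no angular cutoff. It allows
any constant $e<1$ (take $\alpha=0$). It also allows viscoelastic spheres
\cite{BP}, for which $1-e(s)$ is of order $s^{1/5}$ as $s\to0$ (take $\gm=1$,
$\alpha=1/5$).

\subsubsection{Dual form of the collision operator}
For $\vp\in C^2(\R^3)$ let $\Delta\vp=\vp(v')+\vp(v_*')-\vp(v)-\vp(v_*)$ and
\[
L_B[\Delta\vp](v,v_*)=|u|^\gm\int_0^\pi b(\cos\theta)\sin\theta
\Big(\int_0^{2\pi}\Delta\vp\dd\phi\Big)\dd\theta,
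\]
where $\phi$ is the azimuth of $\sg$ about $u$. As in \cite{LM}, the collision
operator acts on a positive measure $\mu$ on $\R^3$ through
\[
\la Q(\mu,\mu),\vp\ra=\frac12\iint L_B[\Delta\vp](v,v_*)\dd\mu(v)\dd\mu(v_*).
\]
This vanishes when $\vp$ is affine. By \eqref{loss},
$L_B[\Delta|\cdot|^2]=-d(|u|)$, where
\[
d(|u|)=\frac12\int_{\Sp}B(u,\sg)(1-e^2)|z|^2\dd\sg .
\]
The energy dissipation is therefore
\[
D(\mu)=\frac12\iint d(|v-v_*|)\dd\mu(v)\dd\mu(v_*).
\]
Under {\bf (H1)} we have $Q(g,h)=Q^+(g,h)-\nu_hg$, with
$\nu_h(v)=\int|v-v_*|h(v_*)\dd v_*$ and
\begin{equation}\label{gain}
\int Q^+(g,h)\vp\dd v=\iint|u|\,g(v)h(v_*)\int_{\Sp}\vp(v')\frac{\dd\sg}{4\pi}
\dd v\dd v_* .
\end{equation}

\subsection{Previous results and references}
We recall the works closest to ours and refer to \cite{BP,Vi,CHMR} for surveys.

\subsubsection{The spatially homogeneous equation}
For elastic hard potentials, existence of measure solutions and moment production
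are proved in \cite{LM}, together with uniqueness and stability under angular
cutoff. For inelastic hard spheres the Cauchy problem and the cooling process are
treated in \cite{MMR,MM}, and moment production without cutoff in \cite{JQ}.
Under {\bf (H1)} the homogeneous solutions are global in time.

\subsubsection{Cauchy theory for the inhomogeneous inelastic equation}
Inelastic collisions do not satisfy the $H$-theorem, so the method of DiPerna and
Lions \cite{DL} does not apply; see \cite{Vi}. Global solutions have been obtained
in special regimes: near vacuum \cite{Al}, in one dimension under a smallness
condition \cite{BePu}, for weakly inhomogeneous gases in a thermal bath \cite{Tr},
and in a nearly elastic hydrodynamic scaling \cite{ALT}.

\subsubsection{Formation of singularities}
Inelastic particles can undergo infinitely many collisions in finite time
\cite{MY}, and granular gases form dense clusters \cite{GZ}. Singularities are
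known for ideal granular hydrodynamics \cite{FMAL,Ro}. In one dimension, Jabin and
Rey \cite{JR} derived the pressureless Euler system, whose solutions form Dirac
masses, in the limit $\kappa\to0$. Whether the kinetic equation itself blows up at
a fixed $\kappa>0$ is discussed in \cite{CHMR,CSWX}. The second of these papers
studies a simplified model, for which it gives numerical evidence and a blow-up
solution of infinite mass. For the elastic Landau and Boltzmann equations, blow-up
has recently been obtained for very hard potentials, outside the physical range
\cite{BCG,JSW}. To our knowledge, no singular solution with smooth data of finite
mass was known for \eqref{B} under {\bf (H1)}, for any value of $e$.

\subsection{Definitions of measure solutions}
Let $\la v\ra=(1+|v|^2)^{1/2}$. For a measure or a function $F$ on
$\R^3\times\R^3$ we put $\|F\|_s=\int\la v\ra^s\dd|F|$. For a function $g$ of
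$(x,v)$ we put
\[
|g|_k=\sup_{x,v}\la v\ra^k|g(x,v)|,\qquad n_g(x)=\int\la v\ra|g(x,v)|\dd v .
\]
When $x\ne0$ we write $\og=x/|x|$, $\vr=v\cdot\og$ and $\vt=v-\vr\og$. We call $F$
\textbf{radial} if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for all
$O\in SO(3)$.

\begin{definition}[Measure weak solutions]\label{def}
Assume {\bf (H0)}. A Borel family $\{F_t\}_{0\le t\le T}$ of positive measures on
$\R^3\times\R^3$ with $\|F_0\|_2<\infty$ is a \textbf{measure weak solution} of
Eq.~\eqref{B} on $[0,T]$ if the following hold.
\begin{itemize}
\item[(i)] On $\{x\ne0\}$ we have $\dd F_t\dd t=\dd f_{t,x}(v)\dd x\dd t$ for a
Borel family of measures $f_{t,x}$, and
\[
\int_0^T\!\!\int\!\!\iint|v-v_*|^{2+\gm}\dd f_{t,x}(v)\dd f_{t,x}(v_*)\dd x\dd t<\infty.
\]
\item[(ii)] For all $t\in[0,T]$,
\[
\|F_t\|_2+\frac1\kappa\int_0^t\!\!\int D(f_{s,x})\dd x\dd s\le\|F_0\|_2 .
\]
\item[(iii)] For all $t\in[0,T]$ and
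$\vp\in C^2_c([0,T]\times(\R^3\setminus\{0\})\times\R^3)$,
\begin{equation}\label{weak}
\int\vp(t)\dd F_t-\int\vp(0)\dd F_0=\int_0^t\!\!\int\cT\vp\dd F_s\dd s
+\frac1\kappa\int_0^t\!\!\int\la Q(f_{s,x},f_{s,x}),\vp\ra\dd x\dd s .
\end{equation}
\end{itemize}
\end{definition}

By Lemma~\ref{lem:Taylor} below, the last integral converges absolutely. When
$\alpha=0$, the bound in (i) already follows from (ii). The definition is wide on
purpose: $F_t$ may be singular in $v$, and at $x=0$ nothing is required beyond
(ii).

\subsection{Main results}
Given $F_0$ and $R,T>0$, set
\[
\cE=\|F_0\|_2,\qquad
P=-\int_{0<|x|<R}\Big(\vr+\frac{|x|}{T}\Big)\dd F_0 ,
\]
and note that $P\le\cE$. Our condition on the initial datum is
\begin{equation}\label{C}
P>0\qquad\text{and}\qquad\kappa\,TR\le c_0\,\frac{P^{4-\gm}}{\cE^{3-\gm}} .
\end{equation}
Here and below, $c_0,c_1,c_2$ are positive constants, fixed in the proofs, which
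depend only on $\gm,b,\eta,\alpha$. Suppose that $\int_{0<|x|<R}\vr\dd F_0<0$ for
some $R$. Then $P>0$ for large $T$, and \eqref{C} holds for all small $\kappa$.
Equivalently, for fixed $\kappa$, it holds for all large multiples of $F_0$.

\begin{theorem}[Collapse of measure weak solutions]\label{theo1}
Assume {\bf (H0)}. Let $F_t$ be a radial measure weak solution of Eq.~\eqref{B}
on $[0,T]$ whose initial datum satisfies \eqref{C}.
\begin{itemize}
\item[(a)] For all sufficiently small $r>0$,
\[
\frac1r\int_0^T\!\!\int_{r<|x|<2r}|\vr|\dd F_t\dd t\ge c_1\frac{P^2}{\cE},\qquad
\frac1r\int_0^T\!\!\int_{r<|x|<2r}\dd F_t\dd t\ge c_1\frac{P^3}{\cE^2}.
\]
\item[(b)] The density $\rho_t(x)=f_{t,x}(\R^3)$ does not belong to
$L^1(0,T;L^{3/2}(\{|x|<1\}))$.
\item[(c)] If {\bf (H1)} holds and $\dd F_t=f_t\dd x\dd v$ for all $t$, then the
total number of collisions is infinite:
\[
\int_0^T\!\!\int\!\!\iint|v-v_*|f_t(x,v)f_t(x,v_*)\dd v\dd v_*\dd x\dd t=\infty .
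\]
\end{itemize}
\end{theorem}

Thus, in the radial class, the Cauchy problem has no global solution of locally
bounded density. For hard spheres it has no global $L^1$ solution with integrable
gain and loss terms. Our second result concerns smooth data.

\begin{theorem}[Finite time blow-up for hard spheres]\label{theo2}
Assume {\bf (H1)} and let $0\le f_0\in\cS(\R^6)$.
\begin{itemize}
\item[(a)] Eq.~\eqref{B} has a unique maximal solution
$0\le f\in C^\infty([0,T^*);\cS(\R^6))$ with datum $f_0$, where $0<T^*\le\infty$.
If $T^*<\infty$, then
\begin{equation}\label{BKM}
\int_0^{T^*}\sup_{x}\Big(\int\la v\ra f_t(x,v)\dd v\Big)\dd t=\infty .
\end{equation}
\item[(b)] If $f_0$ is radial and satisfies \eqref{C}, then $T^*\le T$.
\end{itemize}
\end{theorem}

At any fixed Knudsen number, the data that blow up are dense among radial data.

\begin{corollary}\label{cor}
Assume {\bf (H1)}, fix $\kappa>0$, and let $0\le f_0\in\cS(\R^6)$ be radial. For
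every $\delta>0$ there is a radial $0\le g\in C_c^\infty(\R^6)$ with
$\int g(\la v\ra^2+|\log g|)\dd x\dd v\le\delta$ such that the solution with datum
$f_0+g$ has $T^*\le\delta$.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor}]
Take a radial $0\le g_1\in C_c^\infty$ of mass $1$, supported in
$\{0<|x|<1,\ \vr<-1\}$. Let $g=\lambda^{-5/2}g_1(x/\lambda,v)$, $R=\lambda$ and
$T=2\lambda$. As $\lambda\to0$, the integral in the statement tends to $0$. For
the datum $f_0+g$ the quantity $\cE$ stays bounded, while
$P\ge\frac12\lambda^{1/2}-O(\lambda^3)$. Since $\kappa TR=2\kappa\lambda^2=o(P^3)$,
condition \eqref{C} holds for small $\lambda$.
\end{proof}

To look beyond $T^*$ we cap the collision frequency and place a small absorber at
the origin. Fix a continuous function $a$ with $1_{[0,2]}\le a\le1_{[0,3]}$. For
$0<\vep\le1$ consider
\begin{equation}\label{Beps}
\cT f^\vep+a_\vep f^\vep=\chi_\vep\,Q(f^\vep,f^\vep),\qquad
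a_\vep(x)=\frac1\vep\,a\Big(\frac{|x|}{\vep}\Big),\qquad
\chi_\vep=\frac{1}{\kappa(1+\vep^3n_{f^\vep})} .
\end{equation}
We keep the absorbed mass at rest at the origin, by setting
\[
m_\vep(t)=\int_0^t\!\!\iint a_\vep f^\vep_s\dd x\dd v\dd s,\qquad
F^\vep_t=f^\vep_t\dd x\dd v+m_\vep(t)\,\delta_{(0,0)} .
\]
From a bounded solution the absorber removes a mass $O(\vep^2)$ only.

\begin{theorem}[Appearance of a Dirac mass]\label{theo3}
Assume {\bf (H1)}, let $0\le f_0\in\cS(\R^6)$, and let $f$, $T^*$ be as in
Theorem~\ref{theo2}.
\begin{itemize}
\item[(a)] Eq.~\eqref{Beps} has a unique global solution $f^\vep\ge0$ with datum
$f_0$ that is continuous and rapidly decaying in $(x,v)$, locally uniformly in
time. The mass of $F^\vep_t$ is constant.
\item[(b)] For each $t<T^*$ we have $\|F^\vep_t-f_t\|_2=O(\vep^2)$ as $\vep\to0$.
\item[(c)] If $f_0$ is radial and satisfies \eqref{C}, then
$m_\vep(T)\ge c_2P^3/\cE^2$ for all small $\vep$. Hence, for each $t\ge T$, every
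weak limit point of $F^\vep_t$ as $\vep\to0$ has an atom of at least this mass at
the origin.
\end{itemize}
\end{theorem}

\begin{remark}
The datum $f_0=\exp(-|x|^2-|x+v|^2)$ has mean velocity $-x$, so $P>0$ for every
$T>1$. When $e=1$, the function $f_0(x-tv,v)$ is Maxwellian in $v$ at every point,
and it is a global smooth solution for every $\kappa$. When $e<1$, however close
to $1$, the solution with the same datum blows up for all small $\kappa$, and
$\limsup_{\kappa\to0}T^*\le1$.
\end{remark}

\begin{remark}
We point out what is not proved. Radial symmetry is used in an essential way, and
we do not know whether blow-up persists under non-radial perturbations. We do not
show that the first singularity, at time $T^*$, lies at the origin. Nor do we show
that the limits in Theorem~\ref{theo3} solve \eqref{B} after $T^*$. Finally, the
constant $c_0$ tends to $0$ in the elastic limit, so nothing is claimed for $e=1$.
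\end{remark}

\subsection{Strategy and plan of the paper}
Along a free trajectory, $\frac{{\rm d}^2}{{\rm d}t^2}|x|=|\vt|^2/|x|$. In a radial
gas the mean of $\vt$ is zero, so only the thermal part of the motion can stop an
inflow. We show that it cannot supply the impulse $P$. For bounded $\vt$, the
dissipation controls the tangential pressure in $L^2_{t,x}$ by $O(\sqrt\kappa)$,
and $1/|x|$ is locally square integrable in $\R^3$. Large $\vt$ in regions of low
density are not controlled in this way. For them we prove a third-order moment
estimate which is uniform in $\kappa$.

Multipliers of this kind go back to Morawetz \cite{Mo} and, in kinetic theory, to
Lions and Perthame \cite{LP}. They become usable here because the second-order
bound on $L_B[\Delta\vp]$, on which \cite{LM} relies, has the same size as the
inelastic dissipation. In one dimension this fact is also behind \cite{JR}.
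Deducing a singularity from an averaged radial momentum is in the spirit of
Sideris \cite{Si}.

Section~\ref{sec2} contains the estimates on $Q$, and Section~\ref{sec3} the moment
production estimate. Theorems~\ref{theo1}, \ref{theo2} and \ref{theo3} are proved
in Sections~\ref{sec4}, \ref{sec5} and \ref{sec6}. Until the end of
Section~\ref{sec4}, the constants $C,C_1,C_2$ depend only on $\gm,b,\eta,\alpha$,
unless otherwise stated.

\section{Estimates on the collision operator}\label{sec2}

The first two lemmas compare $Q$ with the dissipation. The last two concern hard
spheres and are needed only for Theorems~\ref{theo2} and \ref{theo3}.

\subsection{Control by the energy dissipation}

\begin{lemma}[Second-order bound]\label{lem:Taylor}
Assume {\bf (H0)}. Let $\mathcal B$ be the closed ball with diameter $[v,v_*]$.
For $\vp\in C^2(\R^3)$,
\begin{equation}\label{Taylor}
|L_B[\Delta\vp](v,v_*)|\le2A\,|u|^{2+\gm}\max_{\mathcal B}|D^2\vp| .
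\end{equation}
Moreover
\begin{equation}\label{dlow}
s^{2+\gm}\min\{s,1\}^{\alpha}\le C\,d(s)\qquad\forall\,s>0 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Taylor}]
The points $v-z$ and $v_*+z$ lie on $\p\mathcal B$, so $v',v_*'\in\mathcal B$. Put
$M=\max_{\mathcal B}|D^2\vp|$. By Taylor's formula,
\[
\big|\Delta\vp+\beta z\cdot(\nabla\vp(v)-\nabla\vp(v_*))\big|\le M|z|^2 .
\]
The mean of $z$ over the azimuth is $u\sin^2(\theta/2)$, and $\beta$ does not
depend on the azimuth. So the mean of $\Delta\vp$ is at most
$2M|u|^2\sin^2(\theta/2)$ in absolute value, which gives \eqref{Taylor}.

Since $\min\{s\sin(\theta/2),1\}\ge\min\{s,1\}\sin(\theta/2)$, we have
\[
d(s)\ge\frac\eta2\,s^{2+\gm}\min\{s,1\}^\alpha
\int_{\Sp}b(\cos\theta)\sin^{2+\alpha}(\theta/2)\dd\sg .
\]
The last integral is positive because $A>0$.
\end{proof}

\begin{lemma}[Symmetric velocity distributions]\label{lem:sym}
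Assume {\bf (H0)} and fix $\og\in\Sp$. Let $\mu$ be a finite positive measure on
$\R^3$ which is invariant under $v\mapsto\tilde v=\vr\og-\vt$.
\begin{itemize}
\item[(I)] For every $V\ge1$,
\[
\Big(\int_{|\vt|\le V}|\vt|^2\dd\mu\Big)^2\le C_2V^{2-\gm}D(\mu).
\]
\item[(II)] Let $\vp\in C^2(\R^3)$. Suppose that $D^2\vp$ is bounded by $M$, is
$M$-Lipschitz, and is a multiple of the identity at each point of the axis
$\R\og$. Then
\[
\iint|L_B[\Delta\vp]|\dd\mu\dd\mu\le CM\,D(\mu).
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sym}]
Let $U=\max\{|v-v_*|,|v-\tilde v_*|\}$. The transverse parts of $v-v_*$ and
$v-\tilde v_*$ add up to $2\vt$, so $|\vt|\le U$. By \eqref{dlow} and the
invariance of $\mu$,
\begin{equation}\label{U}
\iint U^{2+\gm}\min\{U,1\}^\alpha\dd\mu\dd\mu\le CD(\mu).
\end{equation}

\noindent{\bf Part (I).} Since $\gm+\alpha\le2$, we have
$s^4\le V^{2-\gm}s^{2+\gm}\min\{s,1\}^\alpha$ for $0<s\le V$. By the
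Cauchy--Schwarz inequality,
\[
\Big(\int_{|\vt|\le V}|\vt|^2\dd\mu\Big)^2
\le\iint_{|\vt|\le V}|\vt|^4\dd\mu(v)\dd\mu(v_*)
\le V^{2-\gm}\iint U^{2+\gm}\min\{U,1\}^\alpha\dd\mu\dd\mu .
\]
Now apply \eqref{U}.

\noindent{\bf Part (II).} Fix $v,v_*$ and write $D^2\vp(\vr\og)=\lambda I$. Every
point of $\mathcal B$ is within a distance $|u|+|\vt|\le2U$ of $\vr\og$. Hence the
Hessian of $\vp-\frac\lambda2|\cdot|^2$ is at most $2M\min\{U,1\}$ on $\mathcal B$.
By \eqref{Taylor},
\[
|L_B[\Delta\vp]|\le\tfrac12M\,d(|u|)+4AM\,U^{2+\gm}\min\{U,1\}.
\]
Since $\alpha\le1$, the claim follows from \eqref{U}.
\end{proof}

\subsection{A pointwise estimate on the gain term}
Assume {\bf (H1)}. Let $S_v=\{w:|w|<|v|/2\}$ if $|v|\ge1$, and $S_v=\emptyset$
otherwise. Define the positive bilinear operator
\[
K[h,g](v)=Q^+(g1_{S_v^c},h)(v)+Q^+(h1_{S_v},g)(v).
\]
Then $K[f,f]=Q^+(f,f)$ and $K[h,g]+K[g,h]=Q^+(g,h)+Q^+(h,g)$. The next lemma is an
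inelastic version of estimates of Carleman and Arkeryd \cite{Ca,Ar}.

\begin{lemma}[The gain term is dominated by the loss term]\label{lem:gain}
There is $k_0\ge6$, depending only on $e$, such that for $k\ge k_0$ and $h\ge0$,
\[
K[h,\la\cdot\ra^{-k}](v)\le\la v\ra^{-k}\Big(\frac12\nu_h(v)+C_kn_h\Big),
\]
where $C_k$ depends only on $k$ and $e$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:gain}]
In \eqref{gain}, $z$ is uniformly distributed on the sphere with diameter $[0,u]$,
and its law multiplied by $|u|$ is $\pi^{-1}\delta(z\cdot(z-u))\dd z$. Taking $v'$
as a new variable, we find
\[
Q^+(g,h)(v)=\frac1\pi\iint\delta\big(z\cdot((1-\beta)z-v+q)\big)\,
g(v+\beta z)\,h(q)\dd z\dd q .
\]
Integrating first in $z$, or first in $q$, gives the two formulas
\begin{align}
Q^+(g,h)(v)&=\frac{1}{(1-\beta)^2}\int|v-w|\,h(w)\int_{\Sp}g(v+\lambda y)
\frac{\dd\sg}{4\pi}\dd w,\label{rep1}\\
Q^+(h,g)(v)&=\frac{1}{\pi\beta^2}\int\frac{h(w)}{|v-w|}
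\Big(\int_{E_{v,w}}g\Big)\dd w.\label{rep2}
\end{align}
Here $\lambda=\beta/(1-\beta)\ge1$ and $y=\frac12(v-w-|v-w|\sg)$, and $E_{v,w}$ is
the plane
\[
E_{v,w}=\{q:\ (q-v)\cdot(v-w)=\lambda^{-1}|v-w|^2\}.
\]
Thus $K[h,\la\cdot\ra^{-k}](v)=\int(J_1+J_2)h(w)\dd w$, where $J_1$ comes from
\eqref{rep1} and $J_2$ from \eqref{rep2}.

If $w\in S_v$, the distance from $0$ to $E_{v,w}$ is at least
$v\cdot(v-w)/|v-w|\ge(|v|^2-|w|^2)^{1/2}$. Integrating $\la\cdot\ra^{-k}$ over the
plane gives
\begin{equation}\label{J2}
J_2\le\frac{8\cdot1_{S_v}(w)}{(k-2)|v-w|}\big(\la v\ra^2-|w|^2\big)^{1-k/2}.
\end{equation}

\noindent{\bf Case 1.} $\la w\ra\ge\la v\ra/k$. Outside $S_v$ we have
$\la\cdot\ra\ge\la v\ra/2$, so $J_1\le C_k|v-w|\la v\ra^{-k}$. For $w\in S_v$ we
have $|v-w|\ge\la v\ra/3$, so \eqref{J2} gives $J_2\le C_k\la v\ra^{1-k}$. Hence
$J_1+J_2\le C_k\la w\ra\la v\ra^{-k}$.

\noindent{\bf Case 2.} $\la w\ra<\la v\ra/k$. Then $|v-w|\ge\frac34\la v\ra$. We
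have $y\cdot(v-w)=|y|^2=\tau|v-w|^2$, where $\tau$ is uniformly distributed on
$[0,1]$. Therefore
\[
\la v+\lambda y\ra^2\ge\la v\ra^2+2\lambda|y|^2-|w|^2\ge\la v\ra^2(1-k^{-2}+\tau).
\]
We integrate in $\tau$, and use \eqref{J2} together with
$(1-k^{-2})^{1-k/2}\le2$. This yields
\[
J_1+J_2\le\frac{C}{k(1-\beta)^2}\,|v-w|\la v\ra^{-k}
\]
with an absolute constant $C$. For large $k$ the coefficient is at most $1/2$.
\end{proof}

Since $\nu_h\le\la v\ra n_h$ and $n_h\le C|h|_{k_0}$, it follows that for signed
functions and $k\ge k_0$,
\begin{equation}\label{bil}
|K[h,g]|_k+|\nu_hg|_k\le C_k|h|_{k_0}|g|_{k+1},\qquad
|Q(g,h)|_k\le C_k|g|_{k+1}|h|_{k+1}.
\end{equation}
By \eqref{rep1}, $Q^+(g,h)$ is continuous when $g$ and $h$ are continuous and
rapidly decaying in $v$.

\subsection{A signed stability estimate}
As in \cite[Section~5]{LM}, the point of the next bound is that it involves higher
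moments of only one of the two functions.

\begin{lemma}\label{lem:sign}
Assume {\bf (H1)}. Let $f,g\ge0$ be rapidly decaying functions of $v$ and let
$h=f-g$. Then
\[
\int\big(Q(f,f)-Q(g,g)\big)\la v\ra^2\,{\rm sgn}(h)\dd v
\le2\Big(\int\la v\ra^3f\dd v\Big)\,n_h .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sign}]
The function $W=ff_*-gg_*=hg_*+fh_*$ is symmetric in $(v,v_*)$. By \eqref{loss},
the gain terms contribute at most
\[
\frac12\iint|u|\,|W|\big(\la v\ra^2+\la v_*\ra^2\big)\dd v\dd v_*
=\iint|u|\,|W|\la v\ra^2\dd v\dd v_* .
\]
The loss terms contribute $-\iint|u|\,W\la v\ra^2\,{\rm sgn}(h)\dd v\dd v_*$. It
remains to note that $|W|-W\,{\rm sgn}(h)\le2f|h_*|$ and $|u|\le\la v\ra\la v_*\ra$.
\end{proof}

\section{Moment estimates}\label{sec3}

Fix a smooth function $\zeta$ with $\zeta=0$ on $[0,1]$, $\zeta=1$ on $[2,\infty)$
and $0\le\zeta'\le2$. We write $\zeta_r(s)=\zeta(s/r)$. Inside integrals,
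$\zeta_r$ and $\zeta_r'$ are evaluated at $|x|$.

\subsection{Unbounded test functions}

\begin{lemma}\label{lem:test}
Let $F_t$ be a measure weak solution on $[0,T]$ and let $t\le T$. Let
$\vp\in C^2([0,t]\times\R^6)$ vanish for $|x|\le r$, for some $r>0$. Suppose that
$\la v\ra^{-2}\vp$, $\la v\ra^{-1}\nabla_v\vp$ and $D_v^2\vp$ are bounded, and that
$\cT\vp$ is either nonnegative or $O(\la v\ra^2)$. Then \eqref{weak} holds.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
Apply \eqref{weak} to $\vp\,(1-\zeta_n(|v|))(1-\zeta_L(|x|))$. The Hessians in $v$
of these functions are uniformly bounded. The derivative of the spatial cutoff
contributes $O(nT\cE/L)$. Let $L\to\infty$ and then $n\to\infty$. The collision
term converges by \eqref{Taylor}, Definition~\ref{def}(i) and dominated
convergence. The transport term converges by monotone or dominated convergence.
\end{proof}

\subsection{A multiplier of quadratic growth}
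For constant $e$ a multiplier such as $\vr\la v\ra$ would be enough. When
$e(s)\to1$ as $s\to0$, slow collisions dissipate very little, and the multiplier
must be close to a collision invariant near the axis.

\begin{lemma}\label{lem:mult}
There is a function $\Phi(x,v)$ of class $C^2$ on $\{x\ne0\}$, depending only on
$\vr$ and $|v|$, with the following properties.
\begin{itemize}
\item[(I)] $|\Phi|\le C\la v\ra^2$ and $|\nabla_v\Phi|\le C\la v\ra$. The Hessian
$D_v^2\Phi$ is bounded and Lipschitz in $v$, uniformly in $x$, and it is a
multiple of the identity when $\vt=0$.
\item[(II)] $v\cdot\nabla_x\Phi\ge|\vt|^3/|x|$ and $\vr\Phi\ge|\vr|^3$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mult}]
Let
\[
\Phi_0=2\int_0^{\vr}\sqrt{|v|^2-s^2}\dd s .
\]
This function is homogeneous of degree $2$ in $v$, and it is smooth where
$\vt\ne0$. For $\pm\vr>0$, a change of variable gives
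\[
\Phi_0=\pm|v|^2\Big(\frac\pi2-2\int_0^{|\vt|/|v|}\frac{s^2\dd s}{\sqrt{1-s^2}}\Big).
\]
Near the axis, the last integral is $|\vt|^3/|v|^3$ times a smooth function. So
$\Phi_0$ is $C^2$ on $\{v\neq0\}$, with locally Lipschitz second derivatives.
Consequently $\Phi_1=\zeta(2|v|)\Phi_0$ has a bounded and globally Lipschitz
Hessian in $v$.

On the axis this Hessian equals that of $\pm G(|v|)$, where
$G(s)=\frac\pi2s^2\zeta(2s)$. Thus
\[
D_v^2\Phi_1(s\og)=\frac{G'(|s|)}{s}\,I+\ell(s)\,\og\otimes\og,\qquad
\ell(s)={\rm sgn}(s)\Big(G''(|s|)-\frac{G'(|s|)}{|s|}\Big).
\]
The function $\ell$ is smooth and odd, and it is supported in
$\frac12\le|s|\le1$. Let $\psi$ solve $\psi''=\ell$ with $\psi(0)=\psi'(0)=0$. Then
$\psi$ is odd and $\psi'$ is bounded. Define
\[
\Phi=\Phi_1-\psi(\vr)+(2+\sup|\psi'|)\,\vr .
\]
Property (I) holds by construction.

At fixed $|v|$, the derivative of $\Phi$ with respect to $\vr$ is at least
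$2\zeta(2|v|)|\vt|+2\ge2|\vt|$. Since $v\cdot\nabla_x\vr=|\vt|^2/|x|$, this gives
the first inequality in (II). It also gives $\Phi\ge\Phi_0\ge\frac\pi2\vr^2$ for
$\vr\ge0$. As $\Phi$ is odd in $\vr$, the second inequality follows.
\end{proof}

\subsection{Production of a moment of order three}
Let $F$ be radial, and let $O_x$ be the rotation of angle $\pi$ about $x$. The
points $(x,v)$ and $(x,O_xv)=(O_xx,O_xv)$ lie on the same $SO(3)$-orbit. Averaging
a test function over $SO(3)$, we see that $F$ is invariant under
$(x,v)\mapsto(x,O_xv)$ on $\{x\ne0\}$. Hence, for a radial solution,
Lemma~\ref{lem:sym} applies to $f_{t,x}$ with $\og=x/|x|$ for almost every $(t,x)$.

\begin{proposition}[Moment production]\label{prop:mom}
Assume {\bf (H0)} and let $F_t$ be a radial measure weak solution on $[0,T]$.
There is $C_1\ge1$, independent of $\kappa$ and $T$, such that for all $r>0$
\begin{equation}\label{mom}
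\int_0^T\!\!\int\Big(\zeta_r\frac{|\vt|^3}{|x|}+\zeta_r'\,|\vr|^3\Big)\dd F_t\dd t
\le C_1\cE .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
Take $\vp=\zeta_r(|x|)\Phi$. By Lemma~\ref{lem:mult}(II),
$\cT\vp=\zeta_r\,v\cdot\nabla_x\Phi+\zeta_r'\vr\Phi$ is not less than the integrand
in \eqref{mom}. By Lemma~\ref{lem:mult}(I) and Lemma~\ref{lem:sym}(II),
\[
|\la Q(f_{t,x},f_{t,x}),\vp\ra|\le CD(f_{t,x}).
\]
By Lemma~\ref{lem:test}, the left-hand side of \eqref{mom} is therefore at most
\[
C\Big(\|F_0\|_2+\|F_T\|_2+\frac1\kappa\int_0^T\!\!\int D(f_{t,x})\dd x\dd t\Big)
\le2C\cE .\qedhere
\]
\end{proof}

\section{Collapse of measure weak solutions: Proof of Theorem~\ref{theo1}}\label{sec4}

For $0<r\le R$ define
\[
\cM_r=\int_0^T\!\!\int_{|x|\le3R}\zeta_r\frac{|\vt|^2}{|x|}\dd F_t\dd t,\qquad
\Pi_r=\int_0^T\!\!\int\zeta_r'\,\vr^2\dd F_t\dd t .
\]
The first quantity is the impulse of the centrifugal force. The second is the flux
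of radial momentum at distance about $r$ from the origin.

\subsection*{Step 1. The balance of radial momentum}
We prove that for all small $r$,
\begin{equation}\label{bal}
P/2\le\cM_r+\Pi_r .
\end{equation}
By dominated convergence, there is a smooth nonincreasing function $H$, with
$0\le H\le1$ and $H=0$ on $[R/T,\infty)$, such that
\begin{equation}\label{H}
-\int_{x\ne0}\Big(\vr+\frac{|x|}T\Big)H\Big(\frac{|x|}T\Big)\dd F_0\ge\frac34P .
\end{equation}
For $t<T$ let
\begin{equation}\label{cone}
w(x)=\int_0^{|x|}\zeta_r(s)\dd s,\qquad\xi=\frac{w(x)}{T-t},\qquad
\vp=(T-t)\,(\xi+v\cdot\nabla w)\,H(\xi).
\end{equation}
This function vanishes for $|x|\le r$. It is affine in $v$, so the collision term
in \eqref{weak} is zero. Since $w\ge|x|-2r$, it is supported in $\{|x|\le3R\}$.

We have $\cT\xi=(\xi+v\cdot\nabla w)/(T-t)$ and
$\cT\big(w+(T-t)v\cdot\nabla w\big)=(T-t)D^2w(v,v)$. Therefore
\[
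\cT\vp=(T-t)H(\xi)\Big(\zeta_r\frac{|\vt|^2}{|x|}+\zeta_r'\vr^2\Big)
+H'(\xi)\,(\xi+v\cdot\nabla w)^2 ,
\]
and the last term is nonpositive. Apply Lemma~\ref{lem:test} on $[0,t]$ and let
$t\to T$. Since $|\vp|\le(T-t)(R/T+|v|)$, we obtain
\[
-\frac1T\int\vp(0)\dd F_0\le\cM_r+\Pi_r .
\]
As $r\to0$, the left-hand side tends to the left-hand side of \eqref{H}. This
proves \eqref{bal}.

\subsection*{Step 2. The centrifugal impulse is small}
Let $V=8C_1\cE/P$, so that $V\ge1$. By \eqref{mom}, the region $|\vt|>V$
contributes at most $C_1\cE/V=P/8$ to $\cM_r$. For the remaining region put
\[
p(t,x)=\int_{|\vt|\le V}|\vt|^2\dd f_{t,x}.
\]
By Lemma~\ref{lem:sym}(I) and Definition~\ref{def}(ii),
$\iint p^2\dd x\dd t\le C_2V^{2-\gm}\kappa\cE$. Moreover
$\int_{|x|\le3R}|x|^{-2}\dd x=12\pi R$. Hence
\[
\Big(\int_0^T\!\!\int_{|x|\le3R}\frac{p}{|x|}\dd x\dd t\Big)^2
\le12\pi C_2(8C_1)^{2-\gm}\,\kappa TR\,\frac{\cE^{3-\gm}}{P^{2-\gm}} .
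\]
We now fix $c_0$ by
\begin{equation}\label{c0}
13\pi\,C_2\,(8C_1)^{2-\gm}\,c_0=\frac1{64}.
\end{equation}
By \eqref{C}, the right-hand side of the previous inequality is at most $P^2/64$.
Thus $\cM_r\le P/4$, and \eqref{bal} gives
\begin{equation}\label{Pi}
\Pi_r\ge P/4\qquad\text{for all small }r .
\end{equation}

\subsection*{Step 3. Conclusion}
Recall that $\zeta_r'\le\frac2r1_{\{r<|x|<2r\}}$. By \eqref{mom} and H\"older's
inequality,
\begin{equation}\label{Hol}
\Pi_r^2\le C_1\cE\int_0^T\!\!\int\zeta_r'|\vr|\dd F_t\dd t,\qquad
\Pi_r^3\le(C_1\cE)^2\int_0^T\!\!\int\zeta_r'\dd F_t\dd t .
\end{equation}
Together with \eqref{Pi}, this proves part (a) with $c_1=1/(128C_1^2)$.

Next we have
\[
\frac1r\int_{r<|x|<2r}\rho_t\dd x\le C\|\rho_t\|_{L^{3/2}(\{|x|<2r\})}.
\]
If $\rho$ belonged to the space in part (b), the time integral of the right-hand
side would tend to $0$ as $r\to0$. This contradicts part (a), so part (b) holds.

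Finally, suppose that the integral in part (c) is finite. Then the gain and loss
terms belong to $L^1([0,T]\times\R^6)$. The open set $\{x\times v\ne0\}$ has full
measure, is invariant under free transport, and does not meet $\{x=0\}$. So we may
integrate the equation along almost every trajectory:
\[
f_t(y+tv,v)\le G(y,v):=f_0(y,v)+\frac1\kappa\int_0^TQ^+(f_s,f_s)(y+sv,v)\dd s,
\qquad G\in L^1(\R^6).
\]
The trajectory $y+tv$ spends a time at most $4r/|v|$ in $\{|x|<2r\}$, and it
enters this ball only if $|y\times v|<2r|v|$. Hence
\[
\frac1r\int_0^T\!\!\iint_{|x|<2r}|v|f_t\dd x\dd v\dd t
\le4\iint_{|y\times v|<2r|v|}G\dd y\dd v\longrightarrow0\qquad(r\to0).
\]
This again contradicts part (a). The proof of Theorem~\ref{theo1} is complete.
\qed

\section{Smooth solutions for hard spheres: Proof of Theorem~\ref{theo2}}\label{sec5}

We assume {\bf (H1)} and treat Eqs.~\eqref{B} and \eqref{Beps} together. The value
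$\vep=0$ stands for \eqref{B}, with $a_0=0$. We write
$\chi[h]=\kappa^{-1}(1+\vep^3n_h)^{-1}$ and $[g]_k(t)=\sup_{s\le t}|g_s|_k$. All
equations are understood in integrated form along the trajectories $x+tv$.

\subsection{A linear estimate}

\begin{lemma}\label{lem:lin}
Let $k\ge k_0$, $h\ge0$ and $0\le\chi(t,x)\le1/\kappa$. Suppose that
\[
(\cT+a_\vep+\chi\nu_h)\,g=\chi K[h,\tilde g]+S ,
\]
and that $\Lambda(t)=\sup_x\chi n_{h_t}$ is bounded. Then
\begin{equation}\label{lin}
[g]_k(t)\le|g_0|_k+\frac12[\tilde g]_k(t)
+\int_0^t\big(C_k\Lambda(s)[\tilde g]_k(s)+|S_s|_k\big)\dd s .
\end{equation}
In particular, if $\tilde g=g$ and $[g]_k(t)<\infty$, then
\begin{equation}\label{lin2}
[g]_k(t)\le2\Big(|g_0|_k+\int_0^t|S_s|_k\dd s\Big)
\exp\Big(2C_k\int_0^t\Lambda(s)\dd s\Big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
By Lemma~\ref{lem:gain},
\[
\la v\ra^k\chi|K[h,\tilde g]|\le\big(\tfrac12\chi\nu_h+C_k\Lambda\big)[\tilde g]_k .
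\]
Insert this in Duhamel's formula. Along each trajectory we have
$\int_0^t\chi\nu_h\exp(-\int_s^t\chi\nu_h)\dd s\le1$, which gives \eqref{lin}.
Gronwall's lemma then gives \eqref{lin2}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo2}}

\subsubsection*{Step 1. Local existence and uniqueness}
Let $f_0\ge0$ be continuous, with $|f_0|_k<\infty$ for all $k$. Starting from
$f^0_t=f_0(x-tv,v)$, define continuous functions $f^j\ge0$ by
\[
(\cT+a_\vep+\chi^j\nu_{f^j})f^{j+1}=\chi^jK[f^j,f^j],\qquad f^{j+1}_0=f_0,
\qquad\chi^j=\chi[f^j].
\]
We use \eqref{lin} with $k=k_0$. By induction, $[f^j]_{k_0}\le4|f_0|_{k_0}$ on
$[0,\tau]$, where $\tau=c\kappa/|f_0|_{k_0}$ and $c$ depends only on $e$. In
particular $\chi^jn_{f^j}$ is bounded there by a constant $\bar\Lambda$. A second
induction gives, for every $k\ge k_0$,
\[
[f^j]_k(t)\le4|f_0|_k\,e^{4C_k\bar\Lambda t},\qquad t\le\tau .
\]
The differences $g^j=f^j-f^{j-1}$ satisfy
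$(\cT+a_\vep+\chi^j\nu_{f^j})g^{j+1}=\chi^jK[f^j,g^j]+S^j$, with
\[
S^j=\chi^j\big(K[g^j,f^{j-1}]-\nu_{g^j}f^j\big)
+(\chi^j-\chi^{j-1})\big(K[f^{j-1},f^{j-1}]-\nu_{f^{j-1}}f^j\big).
\]
By \eqref{bil} and the bounds of order $k_0+1$, we have
$|S^j|_{k_0}\le C|g^j|_{k_0}$. Hence
\[
[g^{j+1}]_{k_0}(t)\le\frac12[g^j]_{k_0}(t)+C\int_0^t[g^j]_{k_0}(s)\dd s .
\]
This is a contraction for the norm $\sup_{t\le\tau}e^{-Lt}[\,\cdot\,]_{k_0}(t)$
when $L$ is large. So $f^j$ converges to a continuous solution $f\ge0$, with all
$[f]_k$ finite. The same computation gives uniqueness in this class. In
particular, radial data have radial solutions.

\subsubsection*{Step 2. Continuation}
Let $[0,T^*)$ be the maximal interval of existence in this class, and let
$\Lambda=\sup_x\chi[f]n_f$. Suppose that $T^*<\infty$ and
$\int_0^{T^*}\Lambda\dd t<\infty$. By \eqref{lin2} with $g=h=f$ and $S=0$, the
norm $|f_t|_{k_0}$ is bounded on $[0,T^*)$. Step 1 then extends the solution
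beyond $T^*$, which is impossible. For $\vep=0$ this proves \eqref{BKM}. For
$\vep>0$ we have $\Lambda\le1/(\kappa\vep^3)$, so the solution is global.

\subsubsection*{Step 3. Decay in $x$}
From now on $f_0\in\cS$, and we work on a compact interval of existence. Let
$\varpi=\la x\ra/(1+\delta\la x\ra)$ with $0<\delta<1$. For an integer $l\ge1$,
the function $g=\varpi^lf$ satisfies the equation of Lemma~\ref{lem:lin} with
$h=f$, $\tilde g=g$ and $S=(v\cdot\nabla\varpi^l)f$. We have
$|S|_k\le l\,|\varpi^{l-1}f|_{k+1}$. By \eqref{lin2} and induction on $l$, all the
norms $[\varpi^lf]_k$ are bounded uniformly in $\delta$. Letting $\delta\to0$, we
see that $f$ decays rapidly in $(x,v)$.

\subsubsection*{Step 4. Smoothness}
Let $\vep=0$. For $Y=(y,w)\in\R^6$, the Galilean translation
\[
\tau_Yf_t(x,v)=f_t(x+y+tw,v+w)
\]
commutes with $\cT$ and with $Q$. Put $\p_Y=\tau_Y-1$. We claim that for every
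$m\ge1$ and $k\ge k_0$,
\begin{equation}\label{diff}
[\p_{Y_1}\cdots\p_{Y_m}f]_k\le C_{m,k}\,\delta^m
\qquad\text{whenever }|Y_1|,\dots,|Y_m|\le\delta\le1 .
\end{equation}
Call this difference $g$. The bound holds at $t=0$, since $f_0\in\cS$.

For $m=1$ we have $(\cT+\kappa^{-1}\nu_f)g=\kappa^{-1}K[f,g]+S$, with
$\kappa S=K[g,\tau_{Y_1}f]-\nu_g\tau_{Y_1}f$. So $|S|_k\le C|g|_k$ by \eqref{bil},
and \eqref{diff} follows from \eqref{lin2} and Gronwall's lemma.

For $m\ge2$ we iterate the rule
$\p_YQ(f_1,f_2)=Q(\p_Yf_1,\tau_Yf_2)+Q(f_1,\p_Yf_2)$. By \eqref{bil} and the
induction hypothesis,
\[
\kappa\cT g=Q(g,f)+Q(f,g)+O(\delta^m)
\]
in every norm $|\cdot|_k$. Here we have replaced $Q(g,\tau_{Y_1+\dots+Y_m}f)$ by
$Q(g,f)$. The error is $O(\delta^m)$, because $g=O(\delta^{m-1})$ and
$\p_{Y_1+\dots+Y_m}f=O(\delta)$. Thus $g$ solves an equation of the same form as
before, with $\kappa S=K[g,f]-\nu_gf+O(\delta^m)$, and \eqref{diff} follows in the
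same way.

Dividing \eqref{diff} by $\delta^m$ and letting $\delta\to0$, we find that all
derivatives of $f$ in $(x,v)$ are bounded and decay rapidly in $v$. By
interpolation with Step 3, $f_t$ is bounded in $\cS(\R^6)$ on compact time
intervals. Regularity in time now follows from the equation. This proves part (a).

\subsubsection*{Step 5. Blow-up}
Let $f_0$ be radial and satisfy \eqref{C}, and suppose that $T^*>T$. Then $f$ is a
radial measure weak solution on $[0,T]$, with equality in
Definition~\ref{def}(ii). Its density is bounded, which contradicts
Theorem~\ref{theo1}(b). This proves part (b).
\qed

\section{Appearance of a Dirac mass: Proof of Theorem~\ref{theo3}}\label{sec6}

\subsection*{Proof of part (a)}
Existence, uniqueness and decay were obtained in Steps 1--3 of
Section~\ref{sec5}. Because of this decay, Eq.~\eqref{Beps} can be tested against
functions of polynomial growth. The test function $1$ shows that the mass of
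$F_t^\vep$ is constant. The test function $\la v\ra^2$ gives
\begin{equation}\label{eneps}
\|f^\vep_t\|_2+\int_0^t\!\!\int\chi_\vep D(f^\vep_s)\dd x\dd s
+\int_0^t\|a_\vep f^\vep_s\|_2\dd s=\cE .
\end{equation}

\subsection*{Proof of part (b)}
The difference $h=f-f^\vep$ satisfies
\[
(\cT+a_\vep)h=\chi_\vep\big(Q(f,f)-Q(f^\vep,f^\vep)\big)
+(\kappa^{-1}-\chi_\vep)Q(f,f)+a_\vep f .
\]
We multiply by $\la v\ra^2\,{\rm sgn}(h)$ and integrate over a time interval
$[0,t]$ with $t<T^*$. On this interval $f$ is bounded in $\cS$.

By Lemma~\ref{lem:sign}, the first term on the right contributes at most
$C\|h_s\|_2$ at time $s$. The second contributes $O(\vep^3)$, because
$0\le\kappa^{-1}-\chi_\vep\le\kappa^{-1}\vep^3n_{f^\vep}$ and
$\int n_{f^\vep}\dd x\le\cE$. The third contributes $O(\vep^2)$. By Gronwall's
lemma, $\|h_t\|_2=O(\vep^2)$. Finally,
$m_\vep(t)=\|f_t\|_0-\|f_t^\vep\|_0\le\|h_t\|_2$.

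\subsection*{Proof of part (c)}
The solution $f^\vep$ is radial. We repeat the argument of Section~\ref{sec4} for
$f^\vep$, with $r=\vep$, and we write $m=m_\vep(T)$.

In the proof of Proposition~\ref{prop:mom}, the factor $1/\kappa$ is replaced by
$\chi_\vep$, and the absorber adds at most
$C\int_0^T\|a_\vep f^\vep_t\|_2\dd t$. In view of \eqref{eneps}, the estimate
\eqref{mom} holds for $f^\vep$ with the same constant $C_1$.

The function $\vp$ in \eqref{cone} satisfies $-\vp\le T|v|$. By \eqref{eneps}, the
absorber therefore adds at most
\[
\int_0^T\!\!\iint a_\vep|v|f^\vep_t\dd x\dd v\dd t\le\sqrt{m\cE}
\]
to the right-hand side of \eqref{bal}. So, for small $\vep$,
\[
P/2\le\cM_\vep+\Pi_\vep+\sqrt{m\cE}.
\]

Let $V$ and $p$ be as in Step 2 of Section~\ref{sec4}. Lemma~\ref{lem:sym}(I) now
reads
\[
p^2\le C_2V\kappa\,(1+\vep^3n_{f^\vep})\,\chi_\vep D(f^\vep).
\]
By the Cauchy--Schwarz inequality and \eqref{eneps},
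\begin{align*}
\Big(\int_0^T\!\!\int_{\vep<|x|\le3R}\frac p{|x|}\dd x\dd t\Big)^2
&\le C_2V\kappa\cE\int_0^T\!\!\int_{\vep<|x|\le3R}
\frac{1+\vep^3n_{f^\vep}}{|x|^2}\dd x\dd t\\
&\le C_2V\kappa\cE\,T\,(12\pi R+\vep\cE).
\end{align*}
When $\vep\cE\le\pi R$, this is at most $P^2/64$ by \eqref{C} and \eqref{c0}. Hence
$\cM_\vep\le P/4$ as before.

It remains to bound $\Pi_\vep$. Since $\zeta_\vep'\le2a_\vep$, the second
inequality in \eqref{Hol} gives $\Pi_\vep^3\le2(C_1\cE)^2m$. Since $m\le\cE$, we
also have $\sqrt{m\cE}\le\cE^{2/3}m^{1/3}$. Altogether,
\[
P/4\le\big((2C_1^2)^{1/3}+1\big)\,\cE^{2/3}m^{1/3},
\]
that is, $m_\vep(T)\ge c_2P^3/\cE^2$. The function $m_\vep$ is nondecreasing, so
$F^\vep_t\ge c_2P^3\cE^{-2}\,\delta_{(0,0)}$ for all $t\ge T$. This inequality
passes to weak limits, which completes the proof of Theorem~\ref{theo3}.
\qed

\end{document}
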